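\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Gt}{\widetilde{\Gamma}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{ind}
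\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Counting algebraic points on varieties and definable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a quasi-projective variety over a number field. For every sufficiently large degree that occurs on $Z$ we prove an asymptotic formula, with a power saving error term, for the number of points of that degree and of height at most $X$. The exponent is determined by the degrees and genera of the curves on $Z$. We also show that for a set definable in an o-minimal structure, either the Pila--Wilkie bound $O(X^\eps)$ holds on the whole set in every degree, or the number of points of degree at most $e$ is asymptotic to $cX^\alpha$ for every large $e$. The main step is a version of Schanuel's theorem for linear systems on curves whose error term is almost independent of the linear system.
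\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $k\subseteq\IC$ be a number field of degree $m$, and let $Z$ be a subset of $\IP^n(\IC)$. We write $H$ for the absolute multiplicative Weil height and $h=\log H$. For a positive integer $e$ we put
$$
N(Z,e,X)=\left|\{P\in Z\cap\IP^n(\Qb): [k(P):k]=e,\ H(P)\leq X\}\right|.
$$
This number is finite by Northcott's theorem, and one would like to know how it grows with $X$. For varieties and $e=1$ this is the subject of the conjectures of Manin and Lang, and an answer valid for all $Z$ is out of reach. We shall show that for large $e$ the problem can be solved on every variety, and that the solution extends to definable sets.

The classical estimate for projective space is due to Schmidt \cite{Sch1}.
\begin{theorem}[Schmidt]\label{thmSchmidt}
For $X\geq1$ we have
$$
N(\IP^n,e,X)\leq c(m,n,e)X^{me(e+n)},
$$
and for large $X$ we have $N(\IP^n,e,X)\gg_{k,n,e}X^{me(\max\{e,n\}+1)}$.
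\end{theorem}

Asymptotic formulas for $\IP^n$ were found by Schanuel \cite{Scha} for $e=1$, by Masser and Vaaler \cite{MV} for $n=1$, by Schmidt \cite{Sch2} for $k=\Q$ and $e=2$, by Gao \cite{Gao} for $k=\Q$ and $n>e>2$, and by Widmer \cite{W1} for $n>5e/2+4+2/(me)$. Guignard \cite{Gui} obtained further cases. Quadratic points on certain Fano varieties are counted in \cite{LR} and \cite{BDLPR}. On a single curve one can map a symmetric power to the Jacobian and count in each fiber. Siu \cite[Proposition 6.4]{Siu} does this for the symmetric square of an elliptic curve, and Alvarado \cite{Alv} uses the same map to study points of bounded degree on curves. All these results rely on the special geometry of the variety at hand.

For a set $Z\subseteq\R^n$ definable in an o-minimal structure, Pila and Wilkie \cite{PW} and Pila \cite{Pila} proved that only $O(X^\eps)$ points of bounded degree lie outside the semialgebraic arcs in $Z$. This leaves open how many points there are in total. Barroero and Widmer \cite{BW} brought o-minimality into asymptotic counting, with applications to points of fixed degree and bounded height in view. Their theorem counts lattice points and has a main term only for sets of positive volume. Nevertheless, its uniformity makes it one of our main tools for sets of any dimension.

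We need some terminology. A \emph{curve} is a reduced and irreducible closed subscheme $C\subseteq\IP^n_k$ of dimension one. Over $\Qb$ it splits into $f$ conjugate components, each of some degree $d$ and geometric genus $g$. We put
$$
\deg C=fd,\qquad \chi(C)=f(1-g).
$$
The \emph{index} $\ind C$ is the greatest common divisor of the degrees over $k$ of the closed points on the normalization of $C$. It divides $\deg C$.

\begin{definition}\label{defadm}
A set $Z\subseteq\IP^n(\IC)$ is admissible if one of the following holds.
\begin{enumerate}
\item $Z$ is the set of complex points of a locally closed subvariety of $\IP^n_k$.
\item $k\subseteq\R$, and $Z$ is a subset of $\R^n\subseteq\IP^n(\IC)$ definable in an o-minimal structure over the real field.
\end{enumerate}
We write $\cC(Z)$ for the set of curves that meet $Z$ in infinitely many points, and $\cC_e(Z)$ for the set of $C\in\cC(Z)$ whose index divides $e$.
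\end{definition}

\begin{theorem}\label{main}
For all $k$, $n$ and $\delta$ there are constants $e_0$ and $A$ with the following property. Let $e\geq e_0$, let $Z\subseteq\IP^n(\IC)$ be admissible, and suppose that $\delta$ is the least degree of a curve in $\cC_e(Z)$. Let $\chi$ be the largest value of $\chi(C)$ on the curves of degree $\delta$ in $\cC_e(Z)$, and put
$$
\alpha=\frac{me(e+\chi)}{\delta}.
$$
Then there is a constant $c>0$ such that for all $X\geq1$
\begin{equation}\label{maineq}
\left|N(Z,e,X)-cX^{\alpha}\right|\leq c_ZX^{\alpha-e/\delta+A\log e}.
\end{equation}
Here $c_Z$ depends only on $k$, $e$, $\delta$ and on a definable family of which $Z$ is a fiber.
\end{theorem}

The proof shows that almost all the points lie on curves $C$ with $\deg C=\delta$ and $\chi(C)=\chi$. There may be infinitely many such curves, and $c$ is a convergent sum over all of them and over their divisor classes of degree $e$.

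For $k=\Q$ the exponent of the error term cannot be lowered by more than $A\log e$. Indeed, let $Z$ consist of the points $(1:x:\cdots:x^\delta)$, which have height $H(x)^\delta$. For a large prime $p$ there are $\gg p^e$ polynomials $px^e+a_1x^{e-1}+\cdots+a_e$ with $\sum|a_i|<p$ that are Eisenstein at $2$. Their roots have degree $e$ and height exactly $p^{1/e}$. Thus $N(Z,e,X)$ jumps by $\gg X^{\alpha-e/\delta}$ at $X=p^{\delta/e}$. The lower bound in Theorem \ref{thmSchmidt} shows that a threshold $e_0$ growing with $n$ is necessary. We have not computed a value for $e_0$, and we make no claim about smaller degrees.

On a variety, every large degree is covered.

\begin{corollary}\label{corvar}
Let $V$ be any locally closed subvariety of $\IP^n_k$. For every sufficiently large $e$, either $V$ has no point of degree $e$ over $k$, or \eqref{maineq} holds for $Z=V(\IC)$, with $\delta$ and $A$ bounded independently of $e$. In the second case $N(V,e,X)\sim cX^\alpha$ with $c>0$.
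\end{corollary}

For definable sets we obtain an asymptotic counterpart of the Pila--Wilkie theorem, in which nothing is removed from the set.

\begin{corollary}\label{cordef}
Let $k=\Q$, let $Z\subseteq\R^n$ be definable, and let $N^*(Z,e,X)$ be the number of points of $Z$ of degree at most $e$ and height at most $X$.
\begin{enumerate}
\item If $\cC(Z)$ is empty, then $N^*(Z,e,X)=O(X^\eps)$ for every $e$ and every $\eps>0$.
\item Otherwise, for every sufficiently large $e$ there are $c>0$ and $\alpha\in\Q$ with $N^*(Z,e,X)\sim cX^{\alpha}$. Moreover $\alpha=e^2/\delta+O(e)$, where $\delta$ is the least degree of a curve in $\cC(Z)$.
\end{enumerate}
\end{corollary}

The method also applies to N\'eron--Tate heights and, more generally, to the canonical heights of Call and Silverman \cite{CS}.

\begin{corollary}\label{corcan}
Let $V\subseteq\IP^n_k$ be a closed subvariety, let $\psi:V\to V$ be a $k$-morphism with $\psi^*\cO(1)\cong\cO(q)$ for some $q\geq2$, and let $\hat h_\psi=\lim q^{-i}h\circ\psi^i$. If $e$ is sufficiently large and $V$ has a point of degree $e$, then the number of points of degree $e$ on $V$ with $\hat h_\psi\leq\log X$ is asymptotic to $\hat cX^\alpha$, where $\hat c>0$ and $\alpha$ is as in Theorem \ref{main}.
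\end{corollary}

Here are three examples, each valid for all large $e$. If $V$ contains a line defined over $k$, then $\alpha=me(e+1)$, whatever the Kodaira dimension of $V$. Next, let $V$ be the Jacobian of a curve of genus $2$ with a $k$-point, embedded by $4\Theta$, and suppose its geometric Picard number is one. The curves of least degree are translates of $\Theta$, so $\alpha=me(e-1)/8$. Finally, let $k=\Q$ and $Z=\{(x,y,x^y):1<x,y<2\}$. The semialgebraic arcs in $Z$ lie in the planes where $y$ is rational (see \cite{BD}). The least degree occurs for $y=3/2$, and so $N(Z,e,X)\sim cX^{e(e+1)/3}$.

We now describe the contents of the paper. In Section \ref{secgeom} we use Siegel's lemma to show that few points avoid all curves of small degree. The idea of identifying a point by equations of small height comes from the work of Couveignes \cite{Cou} on counting number fields, which followed Ellenberg and Venkatesh \cite{EV}. Section \ref{secomin} collects what we need from o-minimality. In Section \ref{seccurves} we use descent on Jacobians to show that only $X^{O(\log e)}$ curves and divisor classes can contribute. In Section \ref{secchow} we express the height on a linear system by a polynomial.

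The central argument is in Section \ref{secschanuel}. We have to add up the counts from a growing number of linear systems. Versions of Schanuel's theorem for a height pulled back by a morphism are known, see \cite{Ole}, but we can afford to lose only an arbitrarily small power of the height of the morphism. This is possible because our polynomial is a product of linear forms in each of its two groups of variables. As in the theory of decomposable form inequalities (see \cite{Thu}), we cover the region to be counted by few convex sets and few lattices. The inequality $H\geq1$ bounds the first minimum of each lattice, and the theorem of Barroero and Widmer then gives the same error term for all of them. That error term in turn forces the sum of the leading constants to converge. Theorem \ref{main} is deduced in Section \ref{secproof}, and the corollaries in Section \ref{seccor}.

Standard facts on heights can be found in \cite{BG}. The height of a polynomial is the projective height of its coefficient vector.

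\section{Geometry of numbers}\label{secgeom}
In this section $X\geq1$, and implied constants depend only on $k$, $n$ and $e$.

\begin{lemma}\label{siegel}
Let $P\in\IP^2(\Qb)$ have degree $e$ over $k$ and height at most $X$. Given $2e$ distinct monomials of degree $t$, some nonzero $k$-linear combination of them vanishes at $P$ and has height $O(X^t)$. Up to scalars there are $O(X^{2met})$ combinations of such height.
\end{lemma}
\begin{proof}
The combinations vanishing at $P$ form a subspace $W\subseteq k^{2e}$. Over $\Qb$ it is the orthogonal complement of $e$ conjugate vectors of height at most $X^t$. Hence $\dim W\geq e$, and $W$ has height $O(X^{te})$. By the theorem of Bombieri and Vaaler \cite{BV}, $W$ has a basis for which the product of the heights is $O(X^{te})$. We take the smallest basis vector. The last claim is Theorem \ref{thmSchmidt} for $k$-points of $\IP^{2e-1}$.
\end{proof}

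\begin{proposition}\label{offcurves}
Let $1\leq b<e$ be an integer. The number of points in $\IP^n(\Qb)$ of degree $e$ over $k$ and height at most $X$ that lie on no curve of degree at most $b^n$ is
$$
O\left(X^{me(4e/b+8\sqrt e+n+7)}\right).
$$
\end{proposition}
\begin{proof}
We first count points $P\in\IP^2(\Qb)$ of degree $e$ and height at most $X$ that lie on no curve of degree at most $b$. Put $t_1=\lceil2\sqrt e\rceil$ and $t_2=t_1+\lceil2e/b\rceil$. There are at least $2e$ monomials of degree $t_1$, and we fix $2e$ of them. By Lemma \ref{siegel}, $P$ is a zero of one of $O(X^{2met_1})$ forms of degree $t_1$. Let $G$ be a $k$-irreducible factor of this form that vanishes at $P$. Its degree $s$ satisfies $b<s\leq t_1$. Modulo $G$, the forms of degree $t_2$ make up a space of dimension
$$
\binom{t_2+2}{2}-\binom{t_2-s+2}{2}\geq s(t_2-s)\geq2e.
$$
For each $G$ we fix $2e$ monomials of degree $t_2$ that are linearly independent modulo $G$. By Lemma \ref{siegel} again, $P$ is a zero of one of $O(X^{2met_2})$ forms coprime to $G$. B\'ezout's theorem leaves
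\begin{equation}\label{plane}
O\left(X^{2me(t_1+t_2)}\right)=O\left(X^{me(4e/b+8\sqrt e+6)}\right)
\end{equation}
possibilities for $P$.

Now let $P$ be as in the proposition, so that necessarily $n\geq2$. After permuting the coordinates we have $P=(1:a_1:\cdots:a_n)$. For some integer $0\leq l\leq ne^2$ the number $a_1+la_2+\cdots+l^{n-1}a_n$ generates $k(P)$. So, after one of $O(1)$ linear changes of coordinates over $\Q$, we have $k(a_1)=k(P)$ and $H(P)\ll X$.

Suppose that for each $i=2,\ldots,n$ a nonzero $G_i\in k[x_1,x_i]$ of degree at most $b$ vanishes at $(a_1,a_i)$. Since $e>b$, none of the polynomials $G_i(a_1,x_i)$ is zero. Hence the set $G_2=\cdots=G_n=0$ meets the hyperplane $x_1=a_1$ in a finite set, and its components through $P$ have dimension exactly one. By B\'ezout's inequality $P$ lies on a curve of degree at most $b^{n-1}$, which was excluded.

Therefore one of the points $(1:a_1:a_i)$ is counted by \eqref{plane}. This point determines the field $k(P)$. By Theorem \ref{thmSchmidt} over that field, it determines $P$ up to $O(X^{me(n+1)})$ possibilities.
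\end{proof}

\section{O-minimal structures}\label{secomin}
We follow the terminology of \cite{BW} and \cite{vdD}, and fix an o-minimal structure that contains the semialgebraic sets. By Speissegger's theorem \cite{Spe} we may enlarge it so that $\exp$ is definable. We identify $\IC$ with $\R^2$, and call a subset of $\IP^n(\IC)$ definable if its cone in $\IC^{n+1}$ is. Recall that the finite fibers of a definable family have bounded cardinality.

\begin{theorem}[{Barroero, Widmer \cite[Theorem 1.3]{BW}}]\label{thmBW}
Let $S\subseteq\R^N$ be a fiber of a definable family with bounded fibers, and let $\Lambda\subseteq\R^N$ be a lattice with successive minima $\lambda_1,\ldots,\lambda_N$. Let $V_i(S)$ be the sum of the volumes of the projections of $S$ to the $i$-dimensional coordinate subspaces. Then
$$
\left||S\cap\Lambda|-\frac{\Vol S}{\det\Lambda}\right|\ll1+\sum_{i=1}^{N-1}\frac{V_i(S)}{\lambda_1\cdots\lambda_i},
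$$
with an implied constant depending only on the family.
\end{theorem}

\begin{corollary}\label{corBW}
Let $z>0$, and let $S$ be a fiber of a definable family such that $0<|x|\leq z\lambda_1$ for all $x\in S$. Then
$$
\frac{\Vol S}{\det\Lambda}\ll z^N,\qquad |S\cap\Lambda|\ll z^N,\qquad |S\cap\Lambda|=\frac{\Vol S}{\det\Lambda}+O(z^{N-1}),
$$
with implied constants depending only on the family.
\end{corollary}
\begin{proof}
Minkowski's theorem gives $\det\Lambda\gg\lambda_1^N$, and so the first bound. If $z<1$, then $S\cap\Lambda$ is empty and the other claims follow. If $z\geq1$, we apply Theorem \ref{thmBW} to the definable subfamily of bounded fibers and use $V_i(S)\ll(z\lambda_1)^i$.
\end{proof}

The next result is needed only for part (1) of Corollary \ref{cordef}. It is a variant of Pila's theorem \cite{Pila} in which only curves over $\Q$ are excluded. The proof follows \cite{PW}, with auxiliary polynomials taken from the box principle as in \cite{Wil} and \cite{Hab}.

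\begin{proposition}\label{propPW}
Let $(Z_t)$ be a definable family of subsets of $\R^n$, let $e\geq1$ and $\eps>0$. If $Z_t$ meets every curve over $\Q$ in a finite set, then it contains $O(X^\eps)$ points $x$ with $[\Q(x):\Q]\leq e$ and $\max_iH(x_i)\leq X$. The implied constant is independent of $t$.
\end{proposition}
\begin{proof}
Splitting the fibers and inverting some coordinates, we may assume $Z_t\subseteq[-1,1]^n$. We prove the claim for the fibers of dimension at most $j$ of all families, by induction on $j$. For $j=0$ these fibers have bounded cardinality. Let $j\geq1$.

If $Y\subseteq\R^n$ is an algebraic set defined over $\Q$ with $\dim Y\leq j$, then
\begin{equation}\label{dimdrop}
\dim(Z_t\cap Y)<j.
\end{equation}
Otherwise $Z_t$ would contain a nonempty open part of a $j$-dimensional semialgebraic cell defined over $\Q$. Such a cell projects homeomorphically onto an open subset of a coordinate space $\R^j$. Lifting a short segment with rational endpoints would give an infinite subset of $Z_t$ on a curve over $\Q$. Taking $Y=\R^n$, we see that we may assume $j<n$.

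Let $b$ be a large integer, and let $p$ be the largest integer with $2ep^j\leq b^{j+1}$. By the uniform reparametrization theorem \cite[Corollary 5.2]{PW}, $Z_t$ is covered by the images of $O(1)$ maps $\phi:(0,1)^j\to[-1,1]^n$ of class $C^p$ whose derivatives up to order $p$ are $O(1)$. Let $G\asymp X^{nb}$ be an integer, and cut $(0,1)^j$ into $O(G^{2ej/p})$ cubes of side at most $G^{-2e/p}$. Since $b/p\to0$, the number of cubes is $O(X^{\eps/2})$ if $b$ is large enough.

Fix $\phi$, a cube, and a set $I$ of $j+1$ coordinates. Consider integer polynomials $F$ in these coordinates of degree less than $b$ in each. They have $b^{j+1}$ coefficients, while $F\circ\phi$ has at most $p^j$ Taylor coefficients of order less than $p$ at the center of the cube. The box principle yields $F_I\neq0$, with coefficients of absolute value at most $G$, for which these Taylor coefficients are $O(G^{1-2e})$. Hence $|F_I\circ\phi|\ll G^{1-2e}$ on the cube. At a point $x$ to be counted, Liouville's inequality gives $F_I(x)=0$ or $|F_I(x)|\gg G^{1-e}X^{-enb}$. If $G/X^{nb}$ exceeds a suitable constant, then $F_I$ vanishes at all such points in the image of the cube.

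The common zero set $Y$ of the $F_I$ has dimension at most $j$. The sets $Z_t\cap Y$ are fibers of one definable family. By \eqref{dimdrop} and induction, each contains $O(X^{\eps/2})$ of our points.
\end{proof}

\section{Curves and divisor classes}\label{seccurves}
We fix an integer $D$ and consider curves $C$ of degree at most $D$. From now on $A$ denotes a constant that depends only on $k$, $n$ and $D$, and may increase from one occurrence to the next. It never depends on $e$.

For each $C$ we choose a geometric component $\Gamma$, of degree $d$ and geometric genus $g$. Let $h(\Gamma)$ be the height of its Chow point, and let $K$ be the field generated over $k$ by that point. Then $\Gamma$ is defined over $K$, and $f=[K:k]$ is the number of components of $C$. We write $\Delta_K$ for the discriminant of $K$, and $\nu:\Gt\to\Gamma\subseteq\IP^n_K$ for the normalization. As a scheme over $k$, the curve $\Gt$ is also the normalization of $C$. Divisors on $\Gt$ are defined over $K$ unless stated otherwise. If $E=x_1+\cdots+x_j$ with geometric points $x_i$, we put $\deg E=j$ and
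$$
h(E)=h(\nu(x_1))+\cdots+h(\nu(x_j)).
$$

\begin{lemma}\label{quasifinite}
Let $Y$ be a variety over $\Q$, and let $\pi$ and $\pi'$ be morphisms from $Y$ to projective spaces. If $\pi$ has finite fibers, then $h(\pi'(y))\ll h(\pi(y))+1$ for $y\in Y(\Qb)$.
\end{lemma}
\begin{proof}
By noetherian induction it suffices to treat a dense open subset of an irreducible $Y$. Each ratio of coordinates of $\pi'$ is a root of a nonzero polynomial whose coefficients are forms of a common degree in the coordinates of $\pi$. Where the leading coefficient does not vanish, the height of the root is at most the height of the polynomial plus $\log 2$.
\end{proof}

\begin{lemma}\label{heightcurve}
We have $\log|\Delta_K|\leq A(h(\Gamma)+1)$. If $\Gamma$ contains a set of at least $2(D^2+1)$ algebraic points whose logarithmic heights have average at most $t$, then $h(\Gamma)\leq A(t+1)$.
\end{lemma}
\begin{proof}
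The field $K$ has bounded degree and a generator over $\Q$ of logarithmic height at most $A(h(\Gamma)+1)$. This gives the first claim. For the second, $d^2+1$ of the points have height at most $2t$. Two distinct irreducible curves of degree $d$ share at most $d^2$ points. So, on the variety of tuples $(\Gamma,P_0,\ldots,P_{d^2})$ with distinct $P_i\in\Gamma$, the projection to $(P_0,\ldots,P_{d^2})$ is injective. Now apply Lemma \ref{quasifinite}.
\end{proof}

The locus of geometrically integral curves in the Chow varieties of degree at most $D$ has a finite partition into smooth irreducible affine $\Q$-varieties $B$ with the following two properties.
\begin{enumerate}
\item There are a smooth projective family of curves $\mathcal X\to B$ and a morphism $\mathcal X\to\IP^n$ whose fiber at $\Gamma$ is $\nu:\Gt\to\IP^n$.
\item The relative Jacobian $\mathcal J\to B$ is embedded in some $\IP^N\times B$ by the fourth power of a symmetric relatively ample line bundle.
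\end{enumerate}
Indeed, these objects exist over the function field of any irreducible subvariety and extend to a dense open subset of it, so noetherian induction applies. We fix such a partition. Let $J$ be the Jacobian of $\Gt$, and let $\hat h$ be the N\'eron--Tate height for its embedding in $\IP^N$. The theorem of Silverman and Tate (\cite[Theorem A]{Sil}, see also \cite[Theorem A.1]{DGH}) says that
\begin{equation}\label{ST}
|\hat h(z)-h(z)|\leq A(h(\Gamma)+1)\qquad\text{for all }z\in J(\Qb).
\end{equation}
We also need the usual bound from descent; compare \cite{OT}.

\begin{lemma}\label{rank}
We have $\rank J(K)\leq A(h(\Gamma)+1)$.
\end{lemma}
\begin{proof}
The abelian scheme $\mathcal J$ comes from one over a finitely generated subring of the coordinate ring of $B$. By Lemma \ref{quasifinite}, the values at $\Gamma$ of the generators of this ring have a common denominator $a\in\Z_{>0}$ with $\log a\leq A(h(\Gamma)+1)$. So $J$ has good reduction outside $a$. The field $K'=K(J[2])$ has bounded degree and is unramified over $\Q$ outside $2a\Delta_K$. Hence the logarithms of $|\Delta_{K'}|$ and of the class number $h_{K'}$ are at most $A(h(\Gamma)+1)$. The same bound holds for the number $l$ of places of $K'$ that are infinite or divide $2a$. The proof of the weak Mordell--Weil theorem \cite[\S C.1]{HS} gives $\rank J(K')\leq2g(l+\log_2h_{K'})$.
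\end{proof}

\begin{proposition}\label{classes}
Let $\tau\geq1$ and $e\geq2$. There are at most $\exp(A\tau\log e)$ pairs $(C,M)$ such that $\deg C\leq D$, $h(\Gamma)\leq\tau$, and $M$ is the linear equivalence class of an effective divisor $E$ on $\Gt$ with $\deg E\leq e$ and $h(E)\leq e\tau$.
\end{proposition}
\begin{proof}
By Theorem \ref{thmSchmidt} there are at most $\exp(A\tau)$ possibilities for $\Gamma$. Fix one of them, and fix $j=\deg E$. Let $\iota:\mathcal X\to\mathcal J$ send $x$ to the class of $\cO(dx)\otimes\nu^*\cO(-1)$. The morphism $\mathcal X\to\IP^n\times B$ has finite fibers, so Lemma \ref{quasifinite} and \eqref{ST} give $\hat h(\iota(x))\leq A(h(\nu(x))+\tau)$.

For $E=x_1+\cdots+x_j$ the point $z=\sum\iota(x_i)$ lies in $J(K)$. It depends only on $M$, and it determines $M$ up to $d^{2g}$ possibilities. By the triangle and Cauchy--Schwarz inequalities,
$$
\hat h(z)\leq j\sum_i\hat h(\iota(x_i))\leq Ae^2\tau.
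$$
Among these points $z$ choose a maximal subset whose mutual distances for $\hat h^{1/2}$ exceed $\tau^{1/2}$. Comparing volumes in $J(K)\otimes\R$ and using Lemma \ref{rank}, we see that this subset has at most $(Ae)^{\rank J(K)}\leq\exp(A\tau\log e)$ elements. Every $z$ differs from one of them by a point $z'\in J(K)$ with $\hat h(z')\leq\tau$. By \eqref{ST} and Theorem \ref{thmSchmidt} there are at most $\exp(A\tau)$ such $z'$.
\end{proof}

\section{Chow forms}\label{secchow}
Let $s=(s_1,\ldots,s_r)$ and $u=(u_0,\ldots,u_n)$ be two groups of variables.

\begin{definition}\label{defdd}
Let $K$ be a field of characteristic zero. A form $\Phi\in K[s,u]$ of bidegree $(d,j)$, with $d,j\geq1$, is doubly decomposable if the following hold over every algebraically closed field containing $K$.
\begin{enumerate}
\item For each $s\neq0$, the form $\Phi(s,\cdot)$ is a nonzero product of linear forms.
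\item For each $u$, the form $\Phi(\cdot,u)$ is zero or a product of linear forms.
\end{enumerate}
\end{definition}

\begin{lemma}\label{chow}
Let $Y$ be a smooth projective geometrically connected curve over a field $K$ of characteristic zero, and let $\nu:Y\to\IP^n_K$ be a morphism with $\deg\nu^*\cO(1)=d>0$. Let $E$ be an effective divisor of degree $j>0$, and let $\phi_1,\ldots,\phi_r$ be a basis of its Riemann--Roch space $\cL(E)$. For $s\neq0$ over any extension of $K$ put $E_s=E+\dv(\sum s_i\phi_i)$. Then there is a doubly decomposable $\Phi\in K[s,u]$ of bidegree $(d,j)$ such that $\Phi(s,u)$ is proportional to $\prod_{x\in E_s}u\cdot\nu(x)$ for every $s\neq0$, the points being taken with multiplicity.
\end{lemma}
\begin{proof}
Let $I=\{(x,u)\in Y\times\IP^n:u\cdot\nu(x)=0\}$, with projections $\pi_1$ and $\pi_2$. It is a projective bundle over $Y$, and $\pi_2$ is proper and generically finite of degree $d$. For a geometric point $x$, the divisor $\pi_{2*}\pi_1^*x$ is the hyperplane $u\cdot\nu(x)=0$. Let $F_E\in K[u]$ be a nonzero multiple of $\prod_{x\in E}u\cdot\nu(x)$ by a constant, and put
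\begin{equation}\label{defPhi}
\Phi(s,u)=F_E(u)\Nm_{\pi_2}\Big(\sum s_i\pi_1^*\phi_i\Big),
\end{equation}
where $\Nm_{\pi_2}$ is the norm for the extension of function fields. This is a form of degree $d$ in $s$ with coefficients in $K(u)$.

The divisor of a norm is the push-forward of the divisor \cite[Proposition 1.4]{Ful}. So for $s\neq0$ the divisor of $\Phi(s,\cdot)$ is $\pi_{2*}\pi_1^*E_s$, and $\Phi(s,\cdot)$ is a nonzero polynomial with the stated factorization. Interpolation in $s$ shows that $\Phi\in K[s,u]$. For general $u$ the norm is the product of the $d$ linear forms $\sum s_i\phi_i(x)$ with $u\cdot\nu(x)=0$. The products of linear forms, together with zero, form a Zariski closed set, and so (2) holds for all $u$.
\end{proof}

\begin{lemma}\label{chowheight}
Let $\nu:\Gt\to\IP^n_K$ be as in Section \ref{seccurves}, and let $E$ be an effective divisor on $\Gt$ of degree $j>0$. The basis in Lemma \ref{chow} can be chosen such that
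$$
h(\Phi)\ll h(\Gamma)+h(E)+1,
$$
with an implied constant depending only on $n$, $D$ and $j$.
\end{lemma}
\begin{proof}
The pair $(\Gamma,E)$ is a $K$-point of the $j$-th relative symmetric power of one of the families $\mathcal X\to B$. Let $B'$ be an irreducible subvariety of this symmetric power, and apply Lemma \ref{chow} over the function field of $B'$. Replace $B'$ by a small enough dense open subset. Then the $\phi_i$ specialize to a basis of $\cL(E)$ at every point, by semicontinuity and base change, and the coefficients of $\Phi$ are regular. We may also assume that $\Phi$ specializes to the form \eqref{defPhi} for the specialized basis, because the norm commutes with base change on the open set where $\pi_2$ is finite and flat and the $\phi_i$ are regular.

By noetherian induction we obtain a finite partition into $\Q$-varieties $B'$, on each of which $\Phi$ is given by a morphism to a projective space. The morphism $(\Gamma,E)\mapsto(\Gamma,F_E)$ has finite fibers, and $h(F_E)\leq h(E)+O(1)$. Lemma \ref{quasifinite} completes the proof.
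\end{proof}

\section{A uniform version of Schanuel's theorem}\label{secschanuel}
Let $K$ be a number field of degree $\kappa$, and let $\Phi\in K[s,u]$ be doubly decomposable of bidegree $(d,j)$. For nonzero $s\in K^r$ write $\Phi(s,u)=\prod_{i=1}^ju\cdot P_i$, and put
$$
H_\Phi(s)=\big(H(P_1)\cdots H(P_j)\big)^{1/d}\geq1.
$$
This is a function on $\IP^{r-1}(K)$. Let $K_\infty=\prod_{v\mid\infty}K_v$, and let $W\subseteq K_\infty^r$ be a definable set that is stable under multiplication by $K_\infty^\times$. We write $N_\Phi(W,T)$ for the number of points of $\IP^{r-1}(K)$ that have representatives $s\in W$ and satisfy $H_\Phi(s)\leq T$.

\begin{proposition}\label{schanuel}
Let $\eps>0$ and $\Theta=|\Delta_K|H(\Phi)^\eps$. For all $T>0$ we have
\begin{equation}\label{upper}
N_\Phi(W,T)\ll\Theta T^{r\kappa}.
\end{equation}
If $r\geq3$, then for all $T>0$
\begin{equation}\label{asymp}
N_\Phi(W,T)=c(\Phi,W)T^{r\kappa}+O(\Theta T^{r\kappa-1}),
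\end{equation}
where $c(\Phi,W)\geq0$, and $c(\Phi,W)>0$ if $W$ has positive measure. The implied constants depend only on $n,r,d,j,\kappa,\eps$ and on a definable family of which $W$ is a fiber.
\end{proposition}

The same convention on implied constants holds throughout this section.

For $F=\prod_{i=1}^ju\cdot P_i$ with $P_i\in\IC^{n+1}$, let $\mathsf M(F)$ be the product of the maximum norms of the $P_i$. This is a semialgebraic function of $F$, and by Gelfond's inequality it is comparable to the largest absolute value of a coefficient of $F$. For an infinite place $v$, with embedding $\sigma_v$ and local degree $\kappa_v$, we set
$$
\rho_v(x)=\mathsf M\big((\sigma_v\Phi)(x,\cdot)\big)^{1/d}\quad(x\in K_v^r),\qquad
\rho(x)=\prod_{v\mid\infty}\rho_v(x_v)^{\kappa_v/\kappa}\quad(x\in K_\infty^r).
$$
Note that $\rho_v(\lambda x)=|\lambda|\rho_v(x)$. For nonzero $s\in K^r$, let $(s)$ be the fractional ideal generated by its coordinates, and let $\fc(s)$ be the one generated by the coefficients of $\Phi(s,\cdot)$. Gauss's lemma gives
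\begin{equation}\label{heightformula}
H_\Phi(s)=\rho(s)\Nm(\fc(s))^{-1/(d\kappa)}.
\end{equation}

It is convenient to replace coefficients by values. Let $p$ be the least prime above $j$, let $\zeta$ be a primitive $p$-th root of unity, and put
$$
U=\{(1-\zeta^i)/(1-\zeta):0\leq i<p\}^{n+1}.
$$
The difference of two distinct numbers $(1-\zeta^i)/(1-\zeta)$ is a unit. By Lagrange interpolation, the coefficients of a form of degree $j$ and its values on $U$ are therefore fixed $\Z[\zeta]$-linear combinations of each other. Hence, for any number field $L\supseteq K(\zeta)$ and any extension of $\sigma_v$ to $L$,
\begin{equation}\label{values}
\fc(s)\cO_L=\sum_{u\in U}\Phi(s,u)\cO_L,\qquad \rho_v(x)^d\asymp\max_{u\in U}|(\sigma_v\Phi)(x,\sigma_vu)|.
\end{equation}
We delete from $U$ all $u$ with $\Phi(\cdot,u)=0$, which does not affect \eqref{values}. Multiplying $\Phi$ by an element of $K^\times$ changes neither $H_\Phi$ nor $H(\Phi)$.

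\begin{lemma}\label{normalize}
After such a multiplication, $\Phi$ has coefficients in $\cO_K$, and there are a field $L\supseteq K(\zeta)$ of degree $O(1)$, a number $3\leq Q\leq(2H(\Phi))^{O(1)}$ and a positive integer $R\leq Q$ with the following properties.
\begin{enumerate}[i)]
\item For $u\in U$ we have $\Phi(\cdot,u)=\ell_{u,1}\cdots\ell_{u,d}$, with linear forms $\ell_{u,i}$ over $\cO_L$.
\item For nonzero $s\in K^r$ we have $R(s)^d\subseteq\fc(s)\subseteq(s)^d$.
\item For $v\mid\infty$ and $x\in K_v^r$ we have $|(\sigma_v\ell_{u,i})(x)|\leq Q\rho_v(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
First scale $\Phi$ so that one coefficient is $1$. Factor each $\Phi(\cdot,u)$ so that in all factors but one the first nonzero coefficient is $1$. The coefficients of the factors have height at most $(2H(\Phi))^{O(1)}$, and generate over $K(\zeta)$ a field $L$ of bounded degree. Let $a\in\Z_{>0}$ be the least common denominator of these coefficients and those of $\Phi$. Multiply each factor by $a$, and $\Phi$ by $a^d$. Now i) holds, and all coefficients are algebraic integers whose conjugates are at most $(2H(\Phi))^{O(1)}$ in absolute value.

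Fix $s\neq0$ and a finite place of $L$. For each $u$ choose $i(u)$ such that $|\ell_{u,i(u)}(s)|$ is least. The forms $\ell_{u,i(u)}$ have no common zero $s'\neq0$, since that would give $\Phi(s',\cdot)=0$. So $r$ of them have a determinant $\omega\neq0$. By Cramer's rule,
$$
|\omega|\max_l|s_l|\leq\max_u|\ell_{u,i(u)}(s)|\leq\max_u|\Phi(s,u)|^{1/d}.
$$
Let $R$ be the $d$-th power of the product of the absolute norms of all nonzero determinants of $r$ of the forms $\ell_{u,i}$. Then ii) follows from \eqref{values}. At an infinite place the same argument gives $\max_l|x_l|\leq(2H(\Phi))^{O(1)}\rho_v(x)$, because the conjugates of the algebraic integer $\omega$ are at least $(2H(\Phi))^{-O(1)}$ in absolute value. This proves iii).
\end{proof}

Next we choose a fundamental domain for the units. For $x\in K_\infty^r$ with all $x_v\neq0$, the vector $y(x)=(\log(\rho_v(x_v)/\rho(x)))_v$ lies in the hyperplane $\sum\kappa_vy_v=0$. The units act on this hyperplane through a lattice of translations with first minimum $\gg1$ and covolume $\asymp\Reg_K$, the regulator. Subdividing the parallelepiped spanned by a reduced basis, as in \cite{Sch2} and \cite{W2}, we get a fundamental domain $\Pi$ that is a disjoint union of $O(\Reg_K)$ half-open parallelepipeds of diameter $O(1)$. If the unit rank is zero, $\Pi$ is a point. Put
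$$
S=\{x\in K_\infty^r:\text{all }x_v\neq0,\ y(x)\in\Pi,\ \rho(x)\leq1\}.
$$

\begin{lemma}\label{cover}
The set $S\cap W$ is a disjoint union of $O(\Reg_K(\log Q)^{O(1)})$ sets $S_\beta$. For each of them there is a Euclidean norm $\|\cdot\|_\beta$ on $K_\infty^r$ such that
$$
\rho(x)\ll\|x\|_\beta\quad(x\in K_\infty^r),\qquad \|x\|_\beta\ll1\quad(x\in S_\beta).
$$
In orthonormal coordinates for $\|\cdot\|_\beta$, all dilates of $S_\beta$ are fibers of a definable family that depends only on $n,r,d,j,\kappa$ and the family containing $W$.
\end{lemma}
\begin{proof}
Fix $v$ and omit $\sigma_v$ from the notation. For nonzero $x\in K_v^r$ let $b_{u,i}(x)$ be the least integral power of $2$ that is at least
$$
\max\{|\ell_{u,i}(x)|/\rho_v(x),\,Q^{-d}\}.
$$
By Lemma \ref{normalize} these numbers lie between $Q^{-d}$ and $2Q$, so the tuple $b(x)$ takes $O((\log Q)^{O(1)})$ values. For each $u$ we have $\prod_ib_{u,i}(x)\ll1$. This follows from \eqref{values} if all the maxima are attained by the first entry, and otherwise the product is at most $2Q^{-d}(2Q)^{d-1}$. For a tuple $b$ that occurs, put
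$$
\|x\|_{v,b}^2=\sum_{u,i}|\ell_{u,i}(x)|^2/b_{u,i}^2.
$$
By \eqref{values}, every $x\in K_v^r$ satisfies
$$
\rho_v(x)^d\ll\max_u\prod_i|\ell_{u,i}(x)|\leq\|x\|_{v,b}^d\max_u\prod_ib_{u,i}\ll\|x\|_{v,b}^d.
$$
Conversely, $\|x\|_{v,b}\ll\rho_v(x)$ if $b(x)=b$.

We partition $S\cap W$ according to the tuples $b_v=b(x_v)$ and the small parallelepiped that contains $y(x)$. For a piece $S_\beta$ we pick a point $y^0$ of that parallelepiped and set
$$
\|x\|_\beta^2=\sum_{v}\exp(-2y_v^0)\|x_v\|_{v,b_v}^2.
$$
Since $\sum\kappa_vy^0_v=0$, we have $\rho(x)\leq\max_v\exp(-y_v^0)\rho_v(x_v)\ll\|x\|_\beta$. For $x\in S_\beta$ we have $\exp(-y^0_v)\rho_v(x_v)\ll\rho(x)\leq1$, and so $\|x\|_\beta\ll1$.

Finally, a dilate of $S_\beta$ is defined by one of boundedly many formulas with parameters. The parameters are those of $W$, the coefficients of the $\sigma_v\Phi$ and $\sigma_v\ell_{u,i}$, the number $Q$, the tuples $b_v$, the vertices of the parallelepiped, the change of coordinates, and the dilation factor.
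\end{proof}

\begin{proof}[Proof of Proposition \ref{schanuel}]
Let $\fa$ run over representatives of the $h_K$ ideal classes, and let $w_K$ be the number of roots of unity in $K$. Each point of $\IP^{r-1}(K)$ has exactly $w_K$ representatives $s$ such that $(s)$ is one of the $\fa$ and $y(s)\in\Pi$.

Fix $\fa$. The \emph{type} of a vector $s$ with coordinates in $\fa$ is the tuple $\fb=(\fb_{u,i})$ of divisors of $R\cO_L$ given by
$$
\fb_{u,i}=\ell_{u,i}(s)\fa^{-1}\cO_L+R\cO_L.
$$
For any tuple $\fb$ of divisors of $R\cO_L$ we define an ideal $\fd$ and a number $\gamma=\gamma(\fa,\fb)>0$ by
$$
\fd=R\cO_L+\sum_u\prod_i\fb_{u,i},\qquad \gamma^{d\kappa}=\Nm(\fa)^d\Nm(\fd)^{1/[L:K]}.
$$
Suppose that $(s)=\fa$ and $s$ has type $\fb$. The integral ideal $\fc(s)\fa^{-d}\cO_L$ contains $R$ by Lemma \ref{normalize}, and it agrees with $\fd$ modulo $R$ by \eqref{values}. So it equals $\fd$, and \eqref{heightformula} becomes $H_\Phi(s)=\rho(s)/\gamma$. Hence we have to count these $s$ in the set $\gamma T(S\cap W)$.

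For a tuple $\fb'$ with $\fb_{u,i}\mid\fb'_{u,i}\mid R\cO_L$ and a squarefree ideal $\fn$ of $\cO_K$, consider the lattice
$$
\Lambda=\{x\in K^r: x_1,\ldots,x_r\in\fa\fn,\ \ell_{u,i}(x)\in\fa\fb'_{u,i}\text{ for all }u,i\}
$$
in $K_\infty^r$. It has full rank, as it contains all vectors with coordinates in $R\fa\fn$. M\"obius inversion gives
\begin{equation}\label{moebius}
w_KN_\Phi(W,T)=\sum_{\fa,\fb,\fb',\fn}\mu(\fn)\prod_{u,i}\mu(\fb'_{u,i}\fb_{u,i}^{-1})\sum_\beta|\Lambda\cap\gamma TS_\beta|.
\end{equation}

Write $\fn=\fn_0\fn_1$, where $\fn_0\mid R$ and $\fn_1$ is coprime to $R$. Let $x\in\Lambda$ be nonzero. By \eqref{values}, $\fc(x)\cO_L$ is contained in $\fa^d\fd$. It is also contained in $\fa^d\fn_1^d\cO_L$, and so in $\fa^d\fd\fn_1^d$. As $H_\Phi(x)\geq1$, formula \eqref{heightformula} and Lemma \ref{cover} yield
$$
\|x\|_\beta\gg\rho(x)\geq\gamma\Nm(\fn_1)^{1/\kappa}.
$$
Thus Corollary \ref{corBW} applies with $z\asymp T\Nm(\fn_1)^{-1/\kappa}$, and
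\begin{equation}\label{onelattice}
|\Lambda\cap\gamma TS_\beta|=\frac{\Vol(\gamma S_\beta)}{\det\Lambda}T^{r\kappa}+O\left(T^{r\kappa-1}\Nm(\fn_1)^{-r+1/\kappa}\right).
\end{equation}
By the same corollary, the left-hand side and the main term are both $O(T^{r\kappa}\Nm(\fn_1)^{-r})$. The quotient of the volume by the determinant does not depend on the Euclidean structure.

The divisor bound in $L$, Lemma \ref{cover}, and the classical estimate $h_K\Reg_K\ll|\Delta_K|$ show that there are $O(\Theta)$ tuples $(\fa,\fb,\fb',\fn_0,\beta)$. The terms with $\fb'=\fb$ and $\fn=\cO_K$ already count every required vector, and this proves \eqref{upper}.

If $r\geq3$, the sums over $\fn_1$ converge absolutely and are bounded by $\zeta_K(2)\ll1$. Inserting \eqref{onelattice} in \eqref{moebius} gives \eqref{asymp} with $c(\Phi,W)=c'\Vol(S\cap W)$, where $c'$ is independent of $W$. For fixed $\Phi$ the quotient $H_\Phi/H$ is bounded above, so Schanuel's theorem, applied with $W=K_\infty^r$, shows that $c'>0$. Finally, countably many sets $\lambda S$ with $\lambda\in K_\infty^\times$ cover almost all of $K_\infty^r$. Hence $\Vol(S\cap W)>0$ whenever $W$ has positive measure.
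\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}
Put $D=(5\delta)^n$, and let $e$ be large in terms of $k$, $n$ and $\delta$. Until the last paragraph of this section, $Z$ is any admissible set. Implied constants may depend on $k,n,\delta,e$ and on the family containing $Z$, while $A$ keeps the meaning it had in Section \ref{seccurves}. For a curve $C$ we write
$$
\alpha(C)=me(e+\chi(C))/\deg C.
$$

Let $\deg C\leq D$. The number of geometric points of the normalization above singular points of $C$ is bounded in terms of $D$, and so is less than $e$. Therefore the Galois orbits of points of degree $e$ on $C$ correspond bijectively to the prime divisors of degree $j=e/f$ on $\Gt$. If $P$ corresponds to $E$, then $h(E)=jh(P)$. Since $e>D^2$, no point of degree $e$ lies on two different curves of degree at most $D$.

By a \emph{system} we mean a curve $C$ of degree at most $D$ together with a linear equivalence class $M$ of divisors of degree $j=e/f$ on $\Gt$. We denote it simply by $M$, and write $|M|$ for the set of its effective divisors. A curve carries a system if and only if its index divides $e$. As $j\geq e/D$ is large, $M$ is very ample, and its Riemann--Roch space has dimension $r=j+1-g\geq3$.

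We call $E\in|M|$ \emph{simple} if $\nu$ maps its points to $j$ distinct points. Prime divisors are simple, and by Bertini's theorem every system contains a simple divisor. We put
$$
\xi_M=\min\{\exp(h(E)/j):E\in|M|\text{ simple}\}\geq1.
$$
If $\xi_M\leq X$, then Lemma \ref{heightcurve} gives $h(\Gamma)\leq\tau$ with $\tau=A(\log X+1)$. Proposition \ref{classes} now shows that
\begin{equation}\label{fewsystems}
|\{M:\xi_M\leq X\}|\ll X^{A\log e}\qquad(X\geq1).
\end{equation}

For each system choose a simple divisor $E$ attaining $\xi_M$, and let $\Phi$ be the form from Lemma \ref{chowheight}. The map $s\mapsto E_s$ identifies $\IP^{r-1}(K)$ with $|M|$, and $H_\Phi(s)=\exp(h(E_s)/d)$. We have $|\Delta_K|\ll\xi_M^A$ and $H(\Phi)\leq(2\xi_M)^{O(1)}$. The last exponent depends on $e$, but we may choose $\eps$ in Proposition \ref{schanuel} small in terms of $e$. Then $\Theta\ll\xi_M^A$.

Each $k$-embedding $\sigma:K\to\IC$ extends to an $\R$-algebra homomorphism $K_\infty\to\IC$. So $s\in K_\infty^r$ gives $f$ forms $(\sigma\Phi)(\sigma s,u)$ in $u$. If all of them are nonzero and squarefree, let $w(s)$ be the number of pairs $(\sigma,P)$ such that $P\in Z$ and $u\cdot P$ divides $(\sigma\Phi)(\sigma s,u)$. Otherwise put $w(s)=0$. For nonzero $s\in K^r$ we write $w(E_s)=w(s)$. Then $w(E)=0$ unless $E$ is simple. If $E$ is prime, $w(E)$ is the number of points of the corresponding Galois orbit that lie in $Z$. We put
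$$
\Sigma_M(X)=\sum_{E\in|M|,\ h(E)\leq j\log X}w(E).
$$

\begin{lemma}\label{onesystem}
For every system $M$ there is $c_M\geq0$ such that for all $X>0$
\begin{equation}\label{SigmaM}
\Sigma_M(X)=c_MX^{\alpha(C)}+O\left(\xi_M^AX^{\alpha(C)-e/\deg C}\right).
\end{equation}
Moreover,
\begin{equation}\label{decay}
c_M\ll\xi_M^{A-e/\deg C},\qquad \Sigma_M(X)\ll\xi_M^{A-e/\deg C}X^{\alpha(C)},
\end{equation}
and $c_M>0$ if $C\in\cC(Z)$.
\end{lemma}
\begin{proof}
The sets $W_l=\{s:w(s)\geq l\}$, for $l=1,\ldots,e$, are stable under $K_\infty^\times$. They are fibers of boundedly many definable families, with the parameters of $Z$ and the coefficients of the $\sigma\Phi$ as parameters. We apply Proposition \ref{schanuel} to each $W_l$ with $T=X^{j/d}=X^{e/\deg C}$. Since $r\kappa=m(e+\chi(C))$, we have $T^{r\kappa}=X^{\alpha(C)}$, and \eqref{SigmaM} follows.

By the definition of $\xi_M$, we have $\Sigma_M(X)=0$ for $X<\xi_M$. Letting $X$ increase to $\xi_M$ in \eqref{SigmaM} gives the first bound in \eqref{decay}. The second is trivial for $X<\xi_M$, and otherwise it follows from the first and \eqref{SigmaM}.

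Now let $C\in\cC(Z)$. We must show that $W_1$ has positive measure. The $s$ for which some form $(\sigma\Phi)(\sigma s,\cdot)$ is zero or not squarefree form a null set. If $Z$ is a variety, it contains all but finitely many points of $C$. As $M$ has no base points, $w=e$ almost everywhere.

Suppose instead that $k\subseteq\R$ and $Z\subseteq\R^n$. Some component $\sigma\Gamma$ meets $Z$ in an infinite set. This component then equals its complex conjugate, so $\sigma$ is real. By o-minimality, $Z$ contains the image of an open arc of real points of $\sigma\Gt$. Since $M$ is very ample, some real section of $\sigma M$ has a simple zero on this arc. All nearby real sections also have a zero on the arc. Hence $W_1$ has positive measure in this case too.
\end{proof}

\begin{lemma}\label{nonprime}
Let $\cF$ be a set of curves with a common degree $\delta'\leq D$ and a common value $\alpha'=\alpha(C)$, and let $X\geq1$. Taken together, the systems on these curves with $\xi_M\leq X$ contain $O(X^{\alpha'-e/\delta'+A\log e})$ effective divisors $E$ that are not prime and satisfy $h(E)\leq j\log X$.
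\end{lemma}
\begin{proof}
The curves involved satisfy $h(\Gamma)\leq\tau=A(\log X+1)$. Write $E=E_1+E_2$ with nonzero effective divisors $E_i$. By Proposition \ref{classes}, there are $O(X^{A\log e})$ possibilities for $C$ together with the classes of $E_1$ and $E_2$. Fix one of them. Lemma \ref{chowheight} attaches forms $\Phi_1$ and $\Phi_2$ to the two classes, and as before both have $\Theta\ll X^A$. Since the class of $E$ has no base points, $\dim\cL(E_i)\leq r-1$.

With $T=X^{e/\delta'}$, we have to count pairs $(s_1,s_2)$ such that $H_{\Phi_1}(s_1)H_{\Phi_2}(s_2)\leq T$. Both factors are at least $1$. A dyadic decomposition and \eqref{upper} bound the number of pairs by
$$
O\left(X^AT^{(r-1)\kappa}\log(2T)\right)=O\left(X^{A+1}X^{\alpha'-e/\delta'}\right).\qedhere
$$
\end{proof}

\begin{proposition}\label{onefamily}
Let $\cF\subseteq\cC_e(Z)$ be a nonempty set of curves with a common degree $\delta'\leq D$ and a common value $\alpha'=\alpha(C)$. Of the points counted by $N(Z,e,X)$, the number that lie on a curve in $\cF$ is
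$$
c_\cF X^{\alpha'}+O\left(X^{\alpha'-e/\delta'+A\log e}\right),
$$
where $0<c_\cF\ll1$.
\end{proposition}
\begin{proof}
Let $M$ run over the systems on the curves in $\cF$. The number in question is the sum of $w(E)$ over the prime divisors in these systems with $h(E)\leq j\log X$. Only systems with $\xi_M\leq X$ contribute. By Lemma \ref{nonprime}, \eqref{SigmaM} and \eqref{fewsystems}, the sum equals
$$
X^{\alpha'}\sum_{\xi_M\leq X}c_M+O\left(X^{\alpha'-e/\delta'+A\log e}\right).
$$
By \eqref{fewsystems} and \eqref{decay}, the $c_M$ with $Y\leq\xi_M\leq2Y$ add up to $O(Y^{A\log e-e/\delta'})$ for $Y\geq1$. We take $e$ so large that $e/D\geq A\log e+1$. Then $c_\cF=\sum_Mc_M$ converges and is $O(1)$, and the terms with $\xi_M>X$ contribute $O(X^{A\log e-e/\delta'})$. The series is nonempty, and its terms are positive by Lemma \ref{onesystem}.
\end{proof}

It remains to treat the points on no curve of degree at most $D$ in $\cC_e(Z)$. A curve of degree at most $D$ whose index does not divide $e$ has no point of degree $e$. A curve of degree at most $D$ outside $\cC(Z)$ meets $Z$ in $O(1)$ points, because all complex curves of degree at most $D$ belong to one semialgebraic family. By \eqref{fewsystems}, such curves contribute $O(X^{A\log e})$ points in total. The points on no curve of degree at most $D$ are counted by Proposition \ref{offcurves} with $b=5\delta$.

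We group the curves of degree at most $D$ in $\cC_e(Z)$ into sets $\cF$ according to $\deg C$ and $\chi(C)$, and write $\delta_\cF$ and $\alpha_\cF$ for the common values of $\deg C$ and $\alpha(C)$. There are $O(1)$ groups, as $-D^2\leq\chi(C)\leq D$. For large $e$ we have shown that
\begin{equation}\label{expansion}
N(Z,e,X)=\sum_\cF\left(c_\cF+O\left(X^{-e/\delta_\cF+A\log e}\right)\right)X^{\alpha_\cF}+O\left(X^{9me^2/(10\delta)}\right).
\end{equation}

Now let $Z$, $\delta$, $\chi$ and $\alpha$ be as in Theorem \ref{main}. One group has $\delta_\cF=\delta$ and $\alpha_\cF=\alpha$. Any other group of degree $\delta$ has $\alpha_\cF\leq\alpha-me/\delta$. A group of larger degree has $\alpha_\cF\leq me(e+D)/(\delta+1)$. For large $e$, this number and $9me^2/(10\delta)$ are both at most $\alpha-e$. So \eqref{maineq} follows from \eqref{expansion}, and only $O(X^{\alpha-e/\delta})$ of the points lie outside the curves of the first group. This proves Theorem \ref{main}.

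\section{Proofs of the corollaries}\label{seccor}

\begin{proof}[Proof of Corollary \ref{corvar}]
Partition $V$ into finitely many smooth irreducible locally closed $k$-subvarieties $V_i$. Let $I_i$ be the greatest common divisor of the degrees of the closed points of $V_i$. It is already attained on a finite set of closed points. Suppose $\dim V_i>0$. By Bertini's theorem in the form of \cite{KA}, applied over the field of constants of $V_i$, this finite set lies on a smooth irreducible one-dimensional subvariety of $V_i$. Its closure $C_i$ belongs to $\cC(V)$, and $\ind C_i$ divides $I_i$.

Let $e$ exceed the degrees of the zero-dimensional $V_i$. A point of degree $e$ on $V$ lies on some $V_i$ of positive dimension, and then $C_i\in\cC_e(V)$. So the least degree $\delta$ of a curve in $\cC_e(V)$ is at most $\max_i\deg C_i$. Theorem \ref{main} applies once $e$ exceeds the thresholds $e_0$ for these finitely many values of $\delta$.
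\end{proof}

\begin{proof}[Proof of Corollary \ref{cordef}]
Part (1) is Proposition \ref{propPW}. For part (2), let $e_0$ and $D$ be the constants attached to $\delta$ in Section \ref{secproof}. Call an integer $e'\in[e_0,e]$ good if $\cC_{e'}(Z)$ contains a curve of degree $\delta$. All multiples of $\delta$ in this range are good, because the index of a curve divides its degree. By Theorem \ref{main}, the points of good degree number $(c+o(1))X^\alpha$, where $c>0$ and $\alpha$ is the largest of the exponents that occur. Thus $\alpha=e^2/\delta+O(e)$.

By \eqref{expansion} and Theorem \ref{thmSchmidt}, the other degrees contribute $O(X^{\alpha'})$ with
$$
\alpha'=\max\left\{\frac{e(e+D)}{\delta+1},\ \frac{9e^2}{10\delta},\ e_0(e_0+n)\right\}.
$$
For large $e$ we have $\alpha'<\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corcan}]
The functions $q^{-i}h\circ\psi^i$ converge uniformly to $\hat h_\psi$ on $V(\Qb)$, and $\hat h_\psi-h$ is bounded \cite{CS}. By the proof of Corollary \ref{corvar} and the end of Section \ref{secproof}, we only have to count points on the curves in $\cC_e(V)$ with $\deg C=\delta$ and $\chi(C)=\chi$.

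Fix a system $M$ on such a curve, and define $\hat h_\psi(E)$ in the same way as $h(E)$. Lemma \ref{chow}, applied to $\psi^i\circ\nu$, gives a form $\Phi_i$ of bidegree $(dq^i,j)$. The functions $\log H_{\Phi_i}(s)$ converge uniformly to $\hat h_\psi(E_s)/d$. By Proposition \ref{schanuel}, the counting function of each $H_{\Phi_i}$ is asymptotic to a positive constant times $T^{r\kappa}$. By uniform convergence, the number of $E\in|M|$ with $\hat h_\psi(E)\leq j\log X$ is asymptotic to $\hat c_MX^\alpha$ for some $\hat c_M>0$. By Lemma \ref{nonprime} the same holds for the number of prime divisors among them.

Every prime divisor has weight $e$. So by \eqref{decay} their number is $O(\xi_M^{A-e/\delta}X^\alpha)$, uniformly in $M$ and $X$. The series $\sum_M\xi_M^{A-e/\delta}$ converges by \eqref{fewsystems}. Dominated convergence gives the claim with $\hat c=e\sum_M\hat c_M$.
\end{proof}

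\begin{thebibliography}{99}
\bibitem{Alv} M. Alvarado, \emph{Counting algebraic points of bounded degree on curves}, arXiv:2505.04219.
\bibitem{BDLPR} F. Balestrieri, K. Destagnol, J. Lyczak, J. Park and N. Rome, \emph{Counting quadratic points on Fano varieties}, arXiv:2505.17940.
\bibitem{BW} F. Barroero and M. Widmer, \emph{Counting lattice points and o-minimal structures}, Int. Math. Res. Not. (2014), 4932--4957.
\bibitem{BD} N. Bhardwaj and L. van den Dries, \emph{On the Pila--Wilkie theorem}, arXiv:2010.14046.
\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge Univ. Press, 2006.
\bibitem{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.
\bibitem{CS} G. Call and J. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.
\bibitem{Cou} J.-M. Couveignes, \emph{Enumerating number fields}, Ann. of Math. \textbf{192} (2020), 487--497.
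\bibitem{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. \textbf{194} (2021), 237--298.
\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge Univ. Press, 1998.
\bibitem{EV} J. Ellenberg and A. Venkatesh, \emph{The number of extensions of a number field with fixed degree and bounded discriminant}, Ann. of Math. \textbf{163} (2006), 723--741.
\bibitem{Ful} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.
\bibitem{Gao} X. Gao, \emph{On Northcott's theorem}, Ph.D. thesis, University of Colorado, 1995.
\bibitem{Gui} Q. Guignard, \emph{Counting algebraic points of bounded height on projective spaces}, J. Number Theory \textbf{170} (2017), 103--141.
\bibitem{Hab} P. Habegger, \emph{Diophantine approximations on definable sets}, arXiv:1608.04547.
\bibitem{HS} M. Hindry and J. Silverman, \emph{Diophantine Geometry: An Introduction}, Springer, 2000.
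\bibitem{KA} S. Kleiman and A. Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979), 775--790.
\bibitem{LR} C. Le Rudulier, \emph{Points alg\'ebriques de hauteur born\'ee}, Ph.D. thesis, Universit\'e de Rennes 1, 2014.
\bibitem{MV} D. Masser and J. Vaaler, \emph{Counting algebraic numbers with large height II}, Trans. Amer. Math. Soc. \textbf{359} (2007), 427--445.
\bibitem{Ole} M. Olechnowicz, \emph{Heights and morphisms in number fields}, arXiv:2411.13522.
\bibitem{OT} T. Ooe and J. Top, \emph{On the Mordell--Weil rank of an abelian variety over a number field}, J. Pure Appl. Algebra \textbf{58} (1989), 261--265.
\bibitem{Pila} J. Pila, \emph{On the algebraic points of a definable set}, Selecta Math. \textbf{15} (2009), 151--170.
\bibitem{PW} J. Pila and A. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006), 591--616.
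\bibitem{Scha} S. Schanuel, \emph{Heights in number fields}, Bull. Soc. Math. France \textbf{107} (1979), 433--449.
\bibitem{Sch1} W. M. Schmidt, \emph{Northcott's theorem on heights I. A general estimate}, Monatsh. Math. \textbf{115} (1993), 169--181.
\bibitem{Sch2} W. M. Schmidt, \emph{Northcott's theorem on heights II. The quadratic case}, Acta Arith. \textbf{70} (1995), 343--375.
\bibitem{Sil} J. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. \textbf{342} (1983), 197--211.
\bibitem{Siu} H. C. Siu, \emph{On the number of quadratic polynomials with a given portrait}, arXiv:2409.18074.
\bibitem{Spe} P. Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. \textbf{508} (1999), 189--211.
\bibitem{Thu} J. Thunder, \emph{Decomposable form inequalities}, Ann. of Math. \textbf{153} (2001), 767--804.
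\bibitem{W1} M. Widmer, \emph{Counting points of fixed degree and bounded height}, Acta Arith. \textbf{140} (2009), 145--168.
\bibitem{W2} M. Widmer, \emph{Counting primitive points of bounded height}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4793--4829.
\bibitem{Wil} A. Wilkie, \emph{Rational points on definable sets}, in O-minimality and Diophantine Geometry, London Math. Soc. Lecture Note Ser. \textbf{421}, Cambridge Univ. Press, 2015.
\end{thebibliography}

\end{document}
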